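\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\hSH}{\widehat{\mathrm{SH}}}
\newcommand{\hP}{\widehat{\mathcal{P}}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\KMW}{K^{\mathrm{MW}}}
\newcommand{\KM}{K^{\mathrm{M}}}
\newcommand{\et}{\text{\'et}}
\newcommand{\upi}{\underline{\pi}}
\newcommand{\RG}{\mathrm{R}\Gamma}
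\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator*{\colim}{colim}

\title{The Motivic Stable Homotopy Groups of Non-exceptional Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a monoidal functor that lifts cyclotomic Artin--Tate spectra from a finite field to characteristic $0$, after completion at a prime $p$. We then use it to prove a K\"unneth formula for the mod-$p^v$ motivic stable homotopy groups of spheres over a field $F$. The formula expresses these groups, in every bidegree, in terms of the same groups over finite fields and the Milnor--Witt $K$--theory of the cyclotomic extensions of $F$. It holds for every field of characteristic different from $p$ if $p$ is odd, and for every non-exceptional field if $p=2$.
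\end{abstract}

\maketitle

\section*{Introduction}

Let $F$ be a field and let $p$ be a prime invertible in $F$. The motivic cohomology of a cellular variety over $F$ can be recovered from a calculation over the prime field by a K\"unneth theorem, \cite{DI}. In his study of Stiefel varieties, \cite{W}, Williams uses this to extend a calculation for $\mathrm{PGL}_n$ to general fields. To our knowledge there has been no such general reduction for homotopy groups, even for the simplest Stiefel variety, the motivic sphere $\A^n\setminus\{0\}$. In characteristic $0$ its homotopy sheaves agree in a range with those of the sphere spectrum $\one$, by \cite{ABH}. The basic problem is therefore to determine how the groups $\pi_{s,w}(\one)(F)$ depend on $F$.

Over general fields these groups are known for $s\le w$ by Morel, \cite{Morel}, and for $s-w=1,2$ by R\"ondigs, Spitzweck and {\O}stv{\ae}r, \cite{RSO1,RSO2}. Particular bases are treated in \cite{L14,WO,BO}, and the completion at the characteristic has recently been determined by Bachmann and Hopkins, \cite{BH}. The work closest to ours is that of Bachmann, Burklund and Xu, \cite{BBX}. They reconstruct the completed cellular category from the absolute Galois group when the field has small cohomological dimension. They deduce that if $F$ has enough roots of unity, for instance all those of $p$--power order, then its $p$--complete stable homotopy groups are those of $\mathbb{C}$ tensored with $\KMW_*(F)$. A formula of that shape cannot hold in general, since the class $\tau\in\pi_{0,-1}(\one/p)$ is not defined over $F$ unless $\mu_p\subset F$.

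We remove the hypothesis on roots of unity. The idea is to replace $\mathbb{C}$ by a finite field, and to consider the whole cyclotomic tower of $F$ together with its transfers. Call $F$ \emph{non-exceptional} if $p$ is odd, or if $p=2$ and $-1$ is not in the image of the cyclotomic character. For $p=2$ this includes all fields of odd characteristic and all fields containing $\sqrt{-1}$ or $\sqrt{-2}$. The image of the character then lies in an open procyclic group $\Gamma\subset\Z_p^\times$, topologically generated by a prime number $q$. Put $\kappa=\F_q$. A finite $\Gamma$--set $X$ determines \'etale algebras $F_X$ and $\kappa_X$. Write $\Sph$ for $\one$ if $p=2$, and for the plus part of $\one[\frac12]$ if $p$ is odd. Our main result, corollary \ref{c:sphere}, is an isomorphism
\[
\pi_{s,w}(\Sph/p^v)(F)\;\cong\;\Big(\bigoplus_{X}\bigoplus_{m\in\Z}\KMW_m(F_X)\otimes\pi_{s+m,w+m}(\Sph/p^v)(\kappa_X)\Big)\Big/\!\sim
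\]
for all $s$, $w$ and $v$. The relations are the two projection formulas, and linearity with respect to $\eta$ and the symbols of roots of unity. The field $F$ need not contain $\kappa$. For odd $p$ the right-hand side splits into pieces indexed by $m$, and depends only on the absolute Galois group of $F$ with its cyclotomic character; see corollary \ref{c:odd}. The minus part at odd primes is known from \cite{B18}.

We do not treat exceptional fields, such as $\Q$ and $\mathbb{R}$, at the prime $2$. We also do not calculate the groups over finite fields, which are the input to the formula; for these see \cite{WO,BBX}. No form of the Beilinson--Soul\'e vanishing conjecture is assumed.

The paper has two sections and an appendix. The first section constructs, in theorem \ref{t:lift}, a substitute for base change from $\kappa$ to $F$. The method is to describe cellular spectra by means of pure objects, as in \cite{P,HP}, and to compare these with their \'etale realizations over a base of small cohomological dimension, in the spirit of \cite{BO,BBX}.

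The second section shows that $F$ behaves as a flat extension of $\kappa$. This is proved for motivic cohomology in proposition \ref{p:HZ} and for all torsion coefficients in proposition \ref{p:flat}. The K\"unneth formula is theorem \ref{t:main}. The arithmetic input is that the Milnor $K$--groups of the cyclotomic tower are, modulo $p^v$, filtered colimits of permutation modules. We prove this in the appendix. The use of symbols, transfers and permutation modules to generate the \'etale cohomology and $K$--theory of non-exceptional fields goes back to Kahn, \cite{K93,K02}.

\section{Artin--Tate Spectra over a Finite Field}

\subsection{Spectra}

We fix a prime $p$ and an open procyclic subgroup $\Gamma\subset\Z_p^\times$. Thus $\Gamma\cong\Delta\times\Z_p$, with $\Delta$ finite of order prime to $p$, and every open subgroup of $\Gamma$ has $p$--cohomological dimension $1$. By Dirichlet's theorem there is a prime number $q$ that generates $\Gamma$ topologically; we fix one. Put
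\[
\kappa=\F_q,\qquad k=\Q(\mu_{p^\infty})^\Gamma,\qquad S=\Spec\cO_k[1/p].
\]
If $p=2$ then $-1\notin\Gamma$, so $k$ is totally imaginary. The prime $q$ splits in $k$, and we fix a closed point $\Spec\kappa\to S$. Every non-exceptional field admits a map $\Spec F\to S$ for some $\Gamma$. If $p$ is odd we may take $\Gamma=\Z_p^\times$ and $S=\Spec\Z[1/p]$.

The ring $\Z[1/p,\mu_{p^\infty}]$ defines a $\Gamma$--torsor over $S$. For an $S$--scheme $B$ and a finite $\Gamma$--set $X$ we write $B_X$ for the associated finite \'etale cover of $B$, and $X_+\in\SH(B)$ for its suspension spectrum. The spectrum $X_+$ is canonically self-dual. The transfer $f_*$ along a map $f$ of $\Gamma$--sets is induced by the dual of $f$.

We use $\infty$--categories, and write $\map$ for mapping spectra. An object is \emph{built from} a class of objects if it lies in the closure of that class under colimits and extensions. The letter $N$ always denotes a power of $p$. For a field $K$ we write $\pi_{s,w}(E)(K)=[S^{s,w},E_K]$. We write $\cD(K)$ for the $p$--completion of $\SH(K)$ if $p=2$, and for that of the plus part of $\SH(K)[\frac12]$ if $p$ is odd.

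We use the following known results. In them, $B$ is either a finite \'etale cover of $S$ or the spectrum of a finitely generated field over $S$. It has finite $p$--cohomological dimension.

\begin{enumerate}
\item[(a)] \cite{Morel}. For a field $K$ one has $\pi_{s,w}(\one)(K)=0$ if $s<w$, and $\pi_{-m,-m}(\one)(K)=\KMW_m(K)$. Moreover $\KMW_*/\eta=\KM_*$.

\item[(b)] \cite{H,Sp}. After localization at $p$ one has $H\Z\simeq\MGL/(a_1,a_2,\dots)$ over $B$. The effective cover $f_j\MGL$ is built from the $\Sigma^{2b,b}\MGL$ with $b\ge j$, and the slice $s_j\MGL$ is a finite sum of copies of $\Sigma^{2j,j}H\Z$. The groups $\pi_{s,w}(\MGL)(B)$ vanish when $s-w$ is sufficiently negative, so the slice tower converges.

\item[(c)] \cite{V,G}. The Zariski motivic complex $\Z/N(j)$ on $B$ is the truncation in degrees $\le j$ of the derived direct image of $\mu_N^{\otimes j}$ from the \'etale site. For a field $K$ one has $\KM_m(K)/N=H^m_\et(K,\mu_N^{\otimes m})$.

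\item[(d)] \cite{B21}. Let $\cE(B)$ be the category of $p$--complete hypersheaves of spectra on the small \'etale site. There is a colimit-preserving symmetric monoidal realization $r\colon\SH(B)\to\cE(B)$, compatible with base change. It takes $\Sigma^{0,j}H\Z/N$ to $\mu_N^{\otimes j}$. For a split torus $T$, the Kummer maps identify $r\Sigma^\infty_+T$ with $\lim_v\Sigma^\infty_+BT[p^v]$.
\end{enumerate}

Write $\cE(\Gamma)$ for the analogue of $\cE(B)$ on the site of finite $\Gamma$--sets, and $\chi^*\colon\cE(\Gamma)\to\cE(B)$ for the pull-back. The mod-$p$ homology of the tower in (d) is pro-constant in each degree, so its limit commutes with pull-back. The realization of a split torus is therefore pulled back from $\cE(\Gamma)$, naturally with respect to homomorphisms.

\begin{prop}\label{p:vanish}
Let $K$ be a finitely generated field over $S$ of $p$--cohomological dimension at most $d$. Then $\pi_{s,w}(\Sph/N)(K)=0$ whenever $s<-d$.
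\end{prop}

\begin{proof}
We may take $N=p$. If $p$ is odd, a transfer argument allows us to adjoin $\sqrt{-1}$. So we may assume that $K$ is finitely generated over a finite field or a totally imaginary number field, and then $\Sph/p=\one/p$. The slice spectral sequence for $\one/p$ converges by \cite{L13}. By \cite{L14,RSO1}, each slice is a finite sum of spectra $\Sigma^{a,n}H\F_p$ with $a\ge n\ge0$. Such a summand contributes $H^{a-s,n-w}(K;\F_p)$, which vanishes for $s<-d$ by (c).
\end{proof}

\subsection{Pure Objects}

Let $\cC$ be the subcategory of $\SH(\kappa)_{(p)}$ generated under colimits by the objects $\Sigma^{a,b}X_+$, where $a,b\in\Z$ and $X$ is a finite $\Gamma$--set. These generators are compact and dualizable. The category $\cC$ is closed under tensor products and contains all $p$--local cellular spectra.

\begin{dfn}
The category $\cP\subset\cC$ of \emph{pure} objects is the closure of the objects $\Sigma^{2b,b}X_+$ under extensions. A cofiber sequence $A\to A'\to A''$ is \emph{pure} if its terms are pure. We then call $A'\to A''$ a \emph{cover}.
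\end{dfn}

The category $\cP$ is closed under tensor products and duals. Covers are closed under composition and under pull-back along maps in $\cP$.

The spectrum $\MGL$ is the colimit of the spectra $M_j$, where $M_j$ is the $(2j,j)$--fold desuspension of the Thom space of the tautological bundle on $\mathrm{Gr}(j,2j)$. Filter the Grassmannian by open unions of Schubert cells, with the base point in the open cell. By homotopy purity, the cofiber of $\one\to M_j$ is a finite extension of spheres $S^{2b,b}$ with $b\ge1$. The same holds over $S$.

The following is a variant of results of \cite{P,HP}.

\begin{prop}\label{p:universal}
Let $\mathcal{X}$ be a presentably symmetric monoidal stable category. Restriction identifies the colimit-preserving symmetric monoidal functors $\cC\to\mathcal{X}$ with the additive symmetric monoidal functors $\cP\to\mathcal{X}$ that take pure cofiber sequences to cofiber sequences.
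\end{prop}

\begin{proof}
Let $\mathcal{S}$ be the category of additive functors from $\cP^{\mathrm{op}}$ to spectra, with Day convolution. Write $h_A=\tau_{\ge0}\map(-,A)$ for the representable objects. If $\epsilon$ is a pure cofiber sequence, the total cofiber of $h_A\to h_{A'}\to h_{A''}$ is the presheaf of abelian groups
\[
D_\epsilon=\coker\big([-,A']\to[-,A'']\big).
\]
The localizing subcategory $\mathcal{N}$ generated by the $D_\epsilon$ is a tensor ideal, and $\mathcal{S}/\mathcal{N}$ has the stated universal property. We must show that $\mathcal{S}/\mathcal{N}\to\cC$ is an equivalence. Its image contains generators, and its right adjoint $E\mapsto\map(-,E)$ preserves colimits. It therefore suffices to show that the cofiber of $h_A\to\map(-,A)$ lies in $\mathcal{N}$ for $A\in\cP$. This cofiber is built from shifts of the presheaves $[-,\Sigma^nA]$ with $n\ge1$.

Call an additive presheaf of abelian groups \emph{effaceable} if each of its sections is annihilated by some cover. The $D_\epsilon$ are effaceable, and so are sums and subobjects of effaceable presheaves. Every effaceable presheaf is a quotient of a sum of presheaves $D_\epsilon$. It therefore has a resolution by such sums, and lies in $\mathcal{N}$.

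It remains to see that $[-,\Sigma^nA]$ is effaceable. Let $f\colon Z\to\Sigma^nA$ with $Z$ pure. By (b), one has $\MGL^{2b+n,b}(\kappa_X)_{(p)}=0$ for all $b$ and $X$, so $Z\to\Sigma^nA\otimes\MGL$ is null. By compactness $Z\to\Sigma^nA\otimes M_j$ is null for some $j$. This says that the cover $Z\otimes M_j^\vee\to Z$ annihilates $f$.
\end{proof}

\subsection{Comparison with \'Etale Realization}

To avoid questions of convergence for the sphere spectrum over $S$, we build Adams--Novikov completion into the category. For $B$ equal to $S$ or the spectrum of one of its residue fields, put
\[
\hSH(B)=\lim_{[n]\in\mathbf{\Delta}}\mathrm{Mod}_{\MGL^{\otimes(n+1)}}\big(\SH(B)^\wedge_p\big).
\]
This is a presentably symmetric monoidal stable category. It receives a functor from $\SH(B)$, which we omit from the notation. The spectrum of maps in $\hSH(B)$ between objects $Y$ and $Z$ of $\SH(B)$ is the totalization of $\map(Y,(\MGL^{\otimes(\bullet+1)}\otimes Z)^\wedge_p)$. Let $\hP(B)\subset\hSH(B)$ be the closure of the objects $\Sigma^{2b,b}X_+$ under extensions.

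Realization maps $\hSH(B)$ to the category defined in the same way from $\cE(B)$ and $r\MGL$. The fiber of $\one\to r\MGL$ is $1$--connective and $B$ has finite $p$--cohomological dimension, so the bounded-below objects of $\cE(B)$ embed fully faithfully in that category. We thus obtain a symmetric monoidal functor $r\colon\hP(B)\to\cE(B)$, compatible with base change and with mapping spectra.

\begin{prop}\label{p:etale}
Let $B$ be $S$ or $\Spec\kappa$, and let $A,A'\in\hP(B)$. The cofiber $Q$ of
\[
\map(A',A)\longrightarrow\map(rA',rA)
\]
satisfies $\pi_nQ=0$ for $n\ge0$, and $\pi_{-1}Q$ is torsion-free. In particular $r\colon\hP(B)\to\cE(B)$ is fully faithful, and is injective on $[A',\Sigma A]$.
\end{prop}

\begin{proof}
The spectra $Q$ with the stated property are closed under extensions and limits. By duality we may therefore take $A'=\one$ and $A=\Sigma^{2b,b}X_+$, and then replace $A$ by $\MGL^{\otimes(n+1)}\otimes A$ in $\SH(B)^\wedge_p$.

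The spectrum $\MGL^{\otimes(n+1)}$ is a sum of spectra $\Sigma^{2i,i}\MGL$ with $i\ge 0$, with finitely many summands for each $i$. Its slice tower converges by (b). The realization of the tower also converges, since $rf_j\MGL$ is $2j$--connective. We are reduced to studying the cofiber of
\[
\RG_{\mathrm{mot}}(B_X,\Z_p(j))[2j]\longrightarrow\RG_\et(B_X,\Z_p(j))[2j].
\]

If $j<0$ the source vanishes and the target lies in homotopy degrees $\le-2$. If $j=0$ the cofiber lies in degrees $\le-1$, and its top group is $H^1_\et(B_X,\Z_p)$, which is torsion-free.

If $j\ge1$ we claim that the map is an equivalence. For $B=\Spec\kappa$ this follows from (c). Each component of $S_X$ is the spectrum of the ring of $p$--integers in a finite subextension of $\Q(\mu_{p^\infty})$. Such a field has a single prime above $p$, and has no real place if $p=2$. Hence the open subschemes of $S_X$ have $p$--cohomological dimension at most $2$, and the Brauer group of $S_X$ has no $p$--torsion. The first fact and (c) settle the case $j\ge2$. Both facts and the Kummer sequence settle the case $j=1$.
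\end{proof}

\subsection{Lifting from the Finite Field}

The kernel of $\mathrm{Gal}(\bar\kappa/\kappa)\to\Gamma$ has order prime to $p$, so $\cE(\Gamma)\to\cE(\Spec\kappa)$ is fully faithful. Its image is closed under colimits and contains the realizations of the generators of $\cC$. We therefore regard realization as a functor $r\colon\cC\to\cE(\Gamma)$.

An equivariant map $\zeta\colon X\to\mu_{p^\infty}$ defines a unit on $B_X$ for every $S$--scheme $B$, and hence a class $[\zeta]\in\pi_{-1,-1}(\one)(B_X)$.

\begin{thm}\label{t:lift}
Let $K$ be a residue field of $S$. There is a colimit-preserving symmetric monoidal functor $c\colon\cC\to\cD(K)$ with the following properties.
\begin{enumerate}
\item[(i)] $c(\Sigma^{a,b}X_+)\simeq\Sigma^{a,b}X_+$, compatibly with restrictions and transfers. Moreover $c(\eta)=\eta$ and $c([\zeta])=[\zeta]$.
\item[(ii)] $r\circ c\simeq\chi^*\circ r$ as symmetric monoidal functors.
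\item[(iii)] $c(H\Z/N)\simeq H\Z/N$.
\item[(iv)] $c(\Sigma^\infty\PP^n/\PP^{n'})\simeq\Sigma^\infty\PP^n/\PP^{n'}$ for $n'<n$.
\end{enumerate}
At the chosen point $K=\kappa$, the functor $c$ is $p$--completion.
\end{thm}

\begin{proof}
We first show that $\chi^*r\colon\cP\to\cE(S)$ takes values in the essential image of $\hP(S)$. This holds for the objects $\Sigma^{2b,b}X_+$ by (d). Consider a pure cofiber sequence with connecting map $\delta\colon A''\to\Sigma A$, and suppose that $\chi^*rA$ and $\chi^*rA''$ lift to $\tilde A$ and $\tilde A''$. Over a finite field the rational sphere spectrum is $H\Q$, \cite{CD}, and $H^{2b+1,b}(\kappa_X;\Q)=0$. So $\delta$ has finite order. By proposition \ref{p:etale}, the obstruction to lifting $\chi^*r\delta$ lies in a torsion-free group. Hence there is a lift $\tilde\delta\colon\tilde A''\to\Sigma\tilde A$, and its fiber lifts the middle term.

Full faithfulness now gives a symmetric monoidal functor $\tilde c\colon\cP\to\hP(S)$ with $r\tilde c\simeq\chi^*r$. The image of a pure cofiber sequence has the same realization as the cofiber sequence defined by $\tilde\delta$, and is therefore equivalent to it. By proposition \ref{p:universal}, $\tilde c$ extends to a functor $\cC\to\hSH(S)$. Its restriction to the point $\Spec\kappa$ is the canonical functor $\cC\to\hSH(\kappa)$: the two have the same realization on $\cP$, so propositions \ref{p:etale} and \ref{p:universal} apply.

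Next we pass to $K$. Let $I$ be the fiber of $\one\to\MGL$. Then $I^{\otimes n}$ is built from spheres $S^{a,b}$ with $a\ge n$. By proposition \ref{p:vanish}, $\pi_{s,w}(I^{\otimes n}\otimes\Sph/p)(K_X)=0$ for $n>s+2$. It follows that $\cD(K)\to\hSH(K)$ is fully faithful on the thick subcategory generated by the $\Sigma^{a,b}X_+$. The composite $\cP\to\hP(S)\to\hP(K)$ therefore lifts to $\cD(K)$. Let $c$ be the extension of this lift to $\cC$. Property (ii) and the last assertion of the theorem follow from proposition \ref{p:universal}.

The functors $X\mapsto\tilde c(X_+)$ and $X\mapsto X_+$ have the same realization, so they agree as symmetric monoidal functors. They then agree on transfers as well. The map $\eta$ is obtained from the multiplication of $\Gm$, and the Kummer torsors of $\zeta$ are defined by $\Gamma$--sets. By (d), the realizations of $\eta$ and $[\zeta]$ over $S$ are pulled back from $\cE(\Gamma)$. The injectivity in proposition \ref{p:etale} now gives (i).

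The standard affine cover presents $\PP^n$, up to $\A^1$--equivalence, as the colimit of the tori $\Gm^J/\Gm$ for $\emptyset\ne J\subset\{0,\dots,n\}$, with the projections as transition maps. So the realization of $\PP^{n'}\to\PP^n$ is pulled back from $\cE(\Gamma)$. Projective spaces are pure, and (iv) follows from full faithfulness.

It remains to prove (iii). By (b), the cofiber of $\one\to H\Z$ is $p$--locally built from spheres $S^{2b,b}$ with $b\ge1$, both over $\kappa$ and over $S$. These spheres have trivial mapping spectrum to $H\Z$. This remains true in $\hSH(S)$, because $H\Z$ is an $\MGL$--module. The unit of $H\Z$ thus extends uniquely to a map
\[
u\colon\tilde c(H\Z)\longrightarrow H\Z
\]
in $\hSH(S)$. By the same uniqueness, $u$ restricts to the identity over $\kappa$, and its restriction to $K$ is the image of the analogous map $u_K\colon c(H\Z)\to H\Z$ in $\cD(K)$.

Let $Y$ be the $H\F_p$--module over $S$ obtained from the cofiber of $u$ by extension of scalars along $\MGL\to H\F_p$. It is built from the modules $\Sigma^{2b,b}H\F_p$ with $b\ge0$, and it vanishes over $\kappa$. On cellular $H\F_p$--modules, let $W_{\ge n}$ be the colocalization at the localizing subcategory generated by the cells of weight $\ge n$. It preserves colimits. It fixes the cells of weight $\ge n$ and annihilates the others, since motivic cohomology vanishes in negative weights. Hence it commutes with base change.

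The cofiber of $W_{\ge n+1}Y\to W_{\ge n}Y$ is a sum of shifts of $\Sigma^{0,n}H\F_p$, because the cohomology of $S$ in weight $0$ is $\F_p$. It vanishes over $\kappa$, so it is zero. Thus $Y=W_{\ge n}Y$ for every $n$. The latter is built from the $\Sigma^{2b,b}H\F_p$ with $b\ge n$, so $Y_K$ is $n$--connective in the homotopy $t$--structure for every $n$. Therefore $Y_K=0$.

Finally let $C$ be the cofiber of $u_K/p$. It is connective, and we have shown that $H\F_p\otimes C=0$. If $C\neq0$, its lowest nonzero homotopy module $L$ satisfies $L/(p,\eta)=0$. But $p$ and $\eta$ act nilpotently on $C$, since $\eta$ is null on $H\Z$ and, by (i), on $c(H\Z)$. This is a contradiction, so $u_K$ is an equivalence.
\end{proof}

\section{The Stable Homotopy Groups of Fields}

Let $F$ be a field over $S$, and let $K\subset F$ be the residue field at the image point. If $E\in\cC$ is annihilated by a power of $p$, then so is $cE\in\SH(K)$. We shall calculate $\pi_{s,w}(cE)(F)$. Until section \ref{s:kunneth} we assume that $F$ is finitely generated.

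\subsection{Generalities}

By (a), the objects $\Sigma^{m,m}X_+$ are compact projective generators for the connective part of a $t$--structure on $\cC$. The $t$--structure is compatible with the tensor product. Its heart $\cC^\heartsuit$ is the category of additive presheaves of abelian groups on these generators, and the homotopy objects are
\[
\upi_i(E)(X,m)=\pi_{i+m,m}(E)(\kappa_X).
\]
We call $m$ the weight. The dual of a generator is a generator, so tensoring with one is $t$--exact.

We also write $c$ for the composite $\cC\to\cD(K)\to\cD(F)$. Let $c_*$ be its right adjoint, and put $\cO=c_*(\one)$. By (a), $\cO$ is connective. The value of $\upi_0(\cO)/N$ at $(X,-m)$ is $\KMW_m(F_X)/N$ if $p=2$, and $\KM_m(F_X)/N$ if $p$ is odd.

\begin{prop}\label{p:projection}
If $E\in\cC$ is annihilated by a power of $p$, then $E\otimes\cO\to c_*cE$ is an equivalence. Thus $\pi_{s,w}(E\otimes\cO)(\kappa_X)=\pi_{s,w}(cE)(F_X)$.
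\end{prop}

\begin{proof}
The map is an equivalence for dualizable $E$. Modulo $p$ both sides preserve colimits, since $\Sigma^{a,b}X_+/p$ is compact in $\cD(F)$. So the map is an equivalence modulo $p$ for every $E$. Under the hypothesis both sides are annihilated by a power of $p$.
\end{proof}

\subsection{The Case of Motivic Cohomology}

Write $H=H\Z/N\in\cC$. Let $F_\infty$ be the colimit of the algebras $F_{\Gamma/U}$ over the open subgroups $U\subset\Gamma$, and put
\[
V_m=\KM_m(F_\infty)/N=H^m_\et(F_\infty,\mu_N^{\otimes m}).
\]
By proposition \ref{p:perm}, the discrete $\Gamma$--module $V_m$ is a filtered colimit of permutation modules $\Z/N[X]$.

The mapping spectra between the $H$--modules $H\otimes X_+$ are motivic cohomology in weight $0$. They are discrete, and realization identifies these $H$--modules with the permutation modules. For any filtered colimit $V=\colim\Z/N[X_\alpha]$ we may therefore form $H[V]=\colim H\otimes X_{\alpha+}$. It depends only on $V$, and its realization is $V$.

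\begin{prop}\label{p:HZ}
There is an equivalence of $H$--modules
\[
H\otimes\cO\simeq\bigoplus_{m\ge0}\Sigma^{-m,-m}H[V_m].
\]
\end{prop}

\begin{proof}
Let $R=\mathrm{R}\chi_*\Z/N$ be the complex of discrete $\Z/N[\Gamma]$--modules that calculates the \'etale cohomology of $F_\infty$. Its cohomology modules are the $V_m(-m)$, which are free over $\Z/N$. By proposition \ref{p:split} there is an equivalence
\begin{equation}\label{e:split}
\bigoplus_m V_m(-m)[-m]\longrightarrow R .
\end{equation}

For an $H$--module $Y$ in $\cC$, proposition \ref{p:projection} and theorem \ref{t:lift}(ii) give a natural map
\begin{equation}\label{e:compare}
\map_H(Y,H\otimes\cO)=\map_{cH}(cY,cH)\longrightarrow\map_{\Z/N}(\chi^*rY,\Z/N)=\map_{\Z/N}(rY,R).
\end{equation}
Take $Y=\Sigma^{0,-j}H\otimes X_+$. By theorem \ref{t:lift}(iii), the map \eqref{e:compare} is then the comparison from the motivic to the \'etale cohomology of $F_X$ in weight $j$. By (c), it is the truncation to cohomological degrees $\le j$.

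In particular \eqref{e:compare} is an equivalence on mapping \emph{spaces} for $Y=\Sigma^{-m,-m}H\otimes X_+$. Passing to colimits, the same holds for $Y=\Sigma^{-m,-m}H[V_m]$. Hence \eqref{e:split} lifts to a map
\[
\phi\colon\bigoplus_m\Sigma^{-m,-m}H[V_m]\longrightarrow H\otimes\cO.
\]

We test $\phi$ on the generator $\Sigma^{0,-j}H\otimes X_+$, with $X=\Gamma/U$. Apply (c) over the finite fields and pass to filtered colimits. This shows that maps from the generator to the $m$--th summand form the truncation of
\[
\RG(U,V_m(j-m))[-m]
\]
to degrees $\le j$. By \eqref{e:split}, the sum of these complexes over $m$ is $\RG_\et(F_X,\mu_N^{\otimes j})$. Maps from the generator to $H\otimes\cO$ form the same truncation of the same complex. By the naturality of \eqref{e:compare}, $\phi$ is compatible with these identifications, so it is an equivalence.
\end{proof}

\begin{cor}\label{c:heart}
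If $A\in\cC^\heartsuit$ is annihilated by $N$ and $\eta$, then it is an $H$--module, and
\[
A\otimes\cO\simeq\bigoplus_{m\ge0}\Sigma^{-m,-m}A\otimes_HH[V_m].
\]
This object lies in $\cC^\heartsuit$.
\end{cor}

\begin{proof}
One has $\upi_0H=\upi_0(\one)/(N,\eta)$, so $A$ is an $H$--module and $A\otimes\cO=A\otimes_H(H\otimes\cO)$. Each $A\otimes_HH[V_m]$ is a filtered colimit of objects $A\otimes X_+$, and these lie in the heart.
\end{proof}

\subsection{Flatness}

\begin{prop}\label{p:flat}
The functor $-\otimes\cO$ is $t$--exact on the objects of $\cC$ whose homotopy objects are $p$--power torsion.
\end{prop}

\begin{proof}
It is right $t$--exact because $\cO$ is connective. A coconnective object is a filtered colimit of bounded ones. So it suffices to show that $A\otimes\cO\in\cC^\heartsuit$ for each $p$--power torsion object $A\in\cC^\heartsuit$.

The objects $A$ with this property are closed under extensions and filtered colimits. By corollary \ref{c:heart}, they include all those that are also $\eta$--power torsion. If $p$ is odd then $\eta=0$ in $\cC$, and the proof is complete.

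For $p=2$ we need a further argument. Call an object of $\cC^\heartsuit$ \emph{small} if it is annihilated by a power of $p$ and vanishes in all sufficiently negative weights, uniformly in $X$. We claim that if $A$ is small, then $\upi_i(A\otimes\cO)$ is small for each $i$.

We argue by induction on $i$, the case $i<0$ being trivial. Choose a map
\[
E=\bigoplus_\alpha\Sigma^{m_\alpha,m_\alpha}X_{\alpha+}/N\longrightarrow A
\]
that is surjective on $\upi_0$, with the $m_\alpha$ bounded below. The cohomological dimensions of the $\kappa_X$ and $F_X$ are bounded independently of $X$. By proposition \ref{p:vanish}, all homotopy objects of $E$ and of $E\otimes\cO$ are small. The fiber $E'$ of $E\to A$ is then connective with small homotopy objects. Its Postnikov filtration and the inductive hypothesis show that $\upi_{i-1}(E'\otimes\cO)$ is small. The claim follows from the long exact sequence.

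Now let $A$ be any $p$--power torsion object of the heart. We may assume that $A$ is finitely generated, and so small. We may also divide by its $\eta$--power torsion, so that $\eta$ is injective on $A$. The cofiber of $\eta\colon\Sigma^{1,1}A\to A$ is then an $\eta$--torsion object of the heart, and its tensor product with $\cO$ lies in the heart. Consequently $\eta$ is surjective on $\upi_i(A\otimes\cO)$ for $i\ge1$. This object is small and $\eta$ raises the weight by $1$, so it is zero.
\end{proof}

\subsection{The K\"unneth Formula}\label{s:kunneth}

From here on $F$ is an arbitrary field over $S$.

\begin{dfn}
Let $E\in\cC$ be annihilated by a power of $p$. Define $T_{s,w}(E;F)$ to be the quotient of
\[
\bigoplus_{X=\Gamma/U}\ \bigoplus_{m\in\Z}\KMW_m(F_X)\otimes\pi_{s+m,w+m}(E)(\kappa_X)
\]
by the relations
\begin{align*}
f^*a\otimes y&=a\otimes f_*y, & f_*a\otimes y&=a\otimes f^*y,\\
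a\eta\otimes y&=a\otimes\eta y, & a[\zeta]\otimes y&=a\otimes[\zeta]y.
\end{align*}
Here $U$ runs over the open subgroups of $\Gamma$, $f$ over the maps between the orbits $\Gamma/U$, and $\zeta$ over the equivariant maps $X\to\mu_{p^\infty}$.
\end{dfn}

\begin{thm}\label{t:main}
Let $F$ be a field over $S$, and let $E\in\cC$ be annihilated by a power of $p$. For all $s$ and $w$, the map
\[
T_{s,w}(E;F)\longrightarrow\pi_{s,w}(cE)(F),\qquad a\otimes y\longmapsto\operatorname{tr}_{F_X/F}\big(a\cdot c(y)\big),
\]
is an isomorphism.
\end{thm}

\begin{proof}
The map is well defined by theorem \ref{t:lift}(i). Both sides commute with filtered colimits of fields, so we may assume that $F$ is finitely generated. Put $i=s-w$. By proposition \ref{p:flat}, the external product
\[
\upi_i(E)\otimes^\heartsuit\upi_0(\cO)\longrightarrow\upi_i(E\otimes\cO)
\]
is an isomorphism, where $\otimes^\heartsuit$ is the tensor product of the heart. Evaluate it at the one-point set in weight $w$. By proposition \ref{p:projection}, the target becomes $\pi_{s,w}(cE)(F)$.

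The product $\otimes^\heartsuit$ is Day convolution, so the source becomes the coend
\[
\int^{G}\upi_0(\cO)(G^\vee)\otimes\upi_i(E)(\Sigma^{w,w}G)
\]
over the generators $G=\Sigma^{m,m}X_+$. Since $\upi_iE$ is annihilated by a power of $p$, and by $\eta$ if $p$ is odd, we may replace the first factor by $\KMW_m(F_X)$.

The group of maps from $\Sigma^{m,m}X_+$ to $\Sigma^{m',m'}X'_+$ is $\KMW_{m'-m}(\kappa_{X\times X'})_{(p)}$. Every such map is thus a sum of composites of a transfer, a multiplication and a restriction. The $p$--local Milnor--Witt ring of a finite field is generated by $\eta$ and the symbols of roots of unity of $p$--power order. The coend is therefore $T_{s,w}(E;F)$, and the external product is the map in the statement.
\end{proof}

Since $c$ preserves the unit, we obtain the formula of the introduction.

\begin{cor}\label{c:sphere}
Let $F$ be a non-exceptional field, and choose $\Gamma$ so that $F$ is a field over $S$. For all $s$, $w$ and $v\geq 1$,
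\[
\pi_{s,w}(\Sph/p^v)(F)\cong T_{s,w}(\one/p^v;F).
\]
\end{cor}

For odd $p$ the complementary summand of $\pi_{s,w}(\one/p^v)(F)$ is calculated in \cite{B18}. It is the group of locally constant functions from the space of orderings of $F$ to $\pi_{s-w}$ of the classical mod-$p^v$ Moore spectrum.

By theorem \ref{t:lift}(iv), the formula also holds for the stunted projective spaces $\PP^n/\PP^{n'}$. If $F$ has positive characteristic, we may take $q$ to be that characteristic, and then $c$ is base change. In that case theorem \ref{t:main} applies to every stably cellular variety over the prime field. These include the Stiefel varieties and $\mathrm{PGL}_n$, \cite{DI,W}.

\subsection{Odd Primes}

Let $p$ be odd, and take $\Gamma=\Z_p^\times$. Write $\pi_{s,w}(F)$ for $\pi_{s,w}(\Sph/N)(F)$. The objects $\upi_i(\one/N)$ of $\cC^\heartsuit$ are annihilated by $N$ and $\eta$, so they are $H$--modules. Hence $\pi_{s,w}(\kappa_X)$ is a functor of the permutation module $\Z/N[X]$. For a filtered colimit $V=\colim\Z/N[X_\alpha]$, put
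\[
\pi_{s,w}(\kappa;V)=\colim\pi_{s,w}(\kappa_{X_\alpha}).
\]

\begin{cor}\label{c:odd}
Let $p$ be odd, and let $F$ be any field of characteristic different from $p$. Then
\[
\pi_{s,w}(F)\cong\bigoplus_{m\ge0}\pi_{s+m,w+m}\big(\kappa;\,H^m_\et(F_\infty,\mu_N^{\otimes m})\big).
\]
In particular, this group depends up to isomorphism only on the absolute Galois group of $F$ and its cyclotomic character.
\end{cor}\begin{proof}
Suppose that $F$ is finitely generated. By proposition \ref{p:flat}, one has $\upi_i(\cO/N)=\upi_i(\one/N)\otimes\cO$, and corollary \ref{c:heart} gives the result.

In general, define $\cO$ in the same way. Modulo $N$ it is the filtered colimit of the objects attached to the finitely generated subfields of $F$. Propositions \ref{p:projection} and \ref{p:flat} therefore remain true. The proofs of proposition \ref{p:HZ} and corollary \ref{c:heart} do not use finite generation, so the same argument applies.
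\end{proof}

We give two examples. For $F=\mathbb{C}$, the only nonzero module is $V_0=C(\Gamma,\Z/N)$, the module of locally constant functions. So $\pi_{s,w}(\kappa;C(\Gamma,\Z/N))=\pi_{s,w}(\mathbb{C})$.

For $F=\Q_p$ one has $V_0=\Z/N$, and $V_m=0$ for $m\ge2$. By a theorem of Iwasawa, \cite[Chapter XI]{NSW}, the maximal abelian pro-$p$ extension of $F_\infty$ has Galois group $\Z_p[[\Gamma]]\oplus\Z_p(1)$. Hence $V_1\cong C(\Gamma,\Z/N)\oplus\Z/N$, and
\[
\pi_{s,w}(\Q_p)\cong\pi_{s,w}(\F_q)\oplus\pi_{s+1,w+1}(\F_q)\oplus\pi_{s+1,w+1}(\mathbb{C}).
\]

\appendix
\section{Permutation Modules}

This appendix contains the two facts about discrete $\Gamma$--modules that were used in proposition \ref{p:HZ}. The first is in the circle of ideas of \cite{K93,K02}. We include a proof of the form we need.

A lattice $L$ over a finite group $G$ is \emph{coflasque} if $H^1(G',L)=0$ for all subgroups $G'$. We use two results on such lattices. Every $G$--lattice embeds in a coflasque lattice with quotient a permutation lattice, \cite[\S0]{CTS}. If $G$ is cyclic, every coflasque lattice is a direct summand of a permutation lattice, \cite{EM}.

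\begin{prop}\label{p:perm}
Let $F$ be a field over $S$ and let $m\ge0$. The $\Gamma$--module $V_m=\KM_m(F_\infty)/N$ is a filtered colimit of permutation modules $\Z/N[X]$. In particular it is free over $\Z/N$.
\end{prop}

\begin{proof}
Let $M$ be the quotient of $\KM_m(F_\infty)_{(p)}$ by its torsion subgroup. By the norm residue theorem,
\[
D=M\otimes\Q/\Z=H^m_\et(F_\infty,\Q_p/\Z_p(m)).
\]
The algebra $F_\infty$ contains $\mu_{p^\infty}$, so the same theorem shows that $H^{m-1}_\et(F_\infty,\Q_p/\Z_p(m))$ is divisible. Therefore $V_m$ is the $N$--torsion of $D$, which is $M/N$.

Let $U\subset\Gamma$ be open. It has $p$--cohomological dimension $1$, so the map
\[
\KM_m(F_{\Gamma/U})\otimes\Q_p/\Z_p=H^m_\et(F_{\Gamma/U},\Q_p/\Z_p(m))\longrightarrow D^U
\]
is surjective. Hence $(M\otimes\Q)^U\to D^U$ is surjective, and so $H^1(U,M)=0$. Equivalently, $\Ext^1_\Gamma(P,M)=0$ for every permutation lattice $P$.

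Any map to $M$ from a discrete $\Gamma$--module that is finitely generated over $\Z$ factors through a lattice $L$. The action on $L$ factors through a finite cyclic group. Choose an exact sequence $0\to L\to L'\to P\to0$ with $L'$ coflasque and $P$ a permutation lattice. The map $L\to M$ extends to $L'$, and $L'$ is a summand of a permutation lattice. So the original map factors through a permutation lattice.

Apply this to the cokernel of the difference of two maps between permutation lattices over $M$. It follows that the category of permutation lattices over $M$ is filtered, with colimit $M$. Reduction modulo $N$ gives the first assertion. The second holds because flat $\Z/N$--modules are free.
\end{proof}

\begin{prop}\label{p:split}
Let $R$ be a bounded-below complex of discrete $\Z/N[\Gamma]$--modules whose cohomology modules are free over $\Z/N$. Then $R\simeq\bigoplus_mH^m(R)[-m]$.
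\end{prop}

\begin{proof}
Write $\Gamma=\Delta\times\Z_p$, and let $\gamma$ generate $\Z_p$. Let $V$ be a discrete module that is free over $\Z/N$. It is injective over $\Z/N[\Delta]$, so the coinduced module $J=\mathrm{Coind}_\Delta^\Gamma V$ is injective. There is an exact sequence $0\to V\to J\to J\to0$, in which the last map takes a function $h\colon\Z_p\to V$ to $x\mapsto h(\gamma x)-\gamma h(x)$. Thus $V$ has injective dimension at most $1$.

It follows that there are no nonzero maps $\tau^{>m}R\to H^m(R)[1-m]$. So the map $\tau^{\le m}R\to H^m(R)[-m]$ extends to $R$. Together these extensions give an equivalence from $R$ to $\prod_mH^m(R)[-m]$, which agrees with the direct sum.
\end{proof}

\end{document}
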